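\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}

\title[Products of sum sets]{The optimal power of the logarithm for the product of a sum set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that every finite set $A$ of real or complex numbers satisfies
$$|(A+A)(A+A)|\gg\frac{|A|^2}{(\log|A|)^{\delta}(\log\log|A|)^{O(1)}},$$
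where $\delta=0.086\ldots$ is the constant of the Erd\H{o}s multiplication table problem. The same bound holds for $(A-A)(A-A)$. The exponent $\delta$ is best possible, and it replaces the exponent $1$ obtained by Roche-Newton and Rudnev with the Guth--Katz method. For direct products $A\times A$, this settles the Minkowski version of the distinct distance problem up to a power of $\log\log|A|$. The proof shows that every set which comes close to being extremal arises from the integers of a number field of small degree and discriminant.
\end{abstract}

\maketitle

\section{Introduction}

How small can the sets $(A+A)(A+A)$ and $(A-A)(A-A)$ be, if $A$ has $n$ elements? For real $A$, Roche-Newton and Rudnev \cite{RNR} used the work of Guth and Katz \cite{GK} to prove\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\le CY$. The letter $C$ denotes an absolute constant, which may change from line to line. In all proofs, $n$ is sufficiently large.} that both have size
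\begin{equation}\label{old}
\gg \frac{n^2}{\log n}.
\end{equation}
Roche-Newton \cite{RN} then derived \eqref{old} from the Szemer\'edi--Trotter Theorem alone, in a pinned form and for complex sets.

In the other direction, the choice $A=\{1,\dots,n\}$ leads to the multiplication table problem of Erd\H{o}s. Ford \cite{Ford} proved that the number of distinct entries in the $n\times n$ table has order
\begin{equation}\label{ford}
\frac{n^2}{(\log n)^{\delta}(\log\log n)^{3/2}},\qquad \delta=1-\frac{1+\log\log2}{\log 2}=0.086\ldots.
\end{equation}
The gap between \eqref{old} and \eqref{ford} is the counterpart of the gap between $n/\log n$ and $n/\sqrt{\log n}$ in the distinct distance problem. In both cases the lower bound comes from an energy estimate which is itself sharp, so a different argument is needed to improve it. Xu and Zhou \cite{XZ}, confirming a conjecture of Elekes and Ruzsa \cite{ER}, obtained the exponent $\delta$ for the product set of an arithmetic progression of integers. For general sets we know of no improvement on \eqref{old}.

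Our main result determines the power of the logarithm.

\begin{theorem}\label{main}
For all $A,B\subset\C$ with $|A|=|B|=n\ge20$,
$$|(A+B)(A+B)|\gg\frac{n^2}{(\log n)^{\delta}(\log\log n)^{C}}.$$
\end{theorem}

By \eqref{ford}, this is sharp apart from the value of $C$. The case $B=-A$ counts the Minkowski distances $(p_1-q_1)(p_2-q_2)$ determined by $A\times A$. Thus the integers are essentially extremal for this problem. This contrasts with the sum-product problem itself \cite{BSSZ} and with the set $AA+A$ \cite{RSW}, where number fields of large degree give a power saving.

Theorem \ref{main} rests on a structure theorem. For a number field $F$, let $\OO(R)$ be the set of $\gamma\in\OO_F$ whose \emph{house}, the largest modulus of a conjugate, is at most $R$.

\begin{theorem}\label{structure}
There is an absolute constant $C$ such that the following holds for large $n$, with $K=\exp((\log\log n)^C)$. Let $A,B\subset\C$ have $n$ elements each, and suppose that $|(A+B)(A+B)|\le n^2/(\log\log n)^C$. Then there are $w\in\C\setminus\{0\}$ and a number field $F\subset\C$, of degree $d\le\log K$ and with $|\mathrm{disc}\,F|\le K$, such that at least $n^2/10$ pairs $(a,b)\in A\times B$ satisfy
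\begin{equation}\label{core}
a+b\in\bigcup_{1\le q\le K}\frac wq\,\OO(Kn^{1/d}).
\end{equation}
\end{theorem}

Section 2 localises the energy bound of \cite{RN}. In Section 3 we show that if $(A+B)(A+B)$ is small, then so is $A+B$. There we take from OpenAI's proof of the weak pinned distance theorem \cite{OAI} the idea of reading the product formula as an identity for overlaps of balls, with random grids at the infinite places. Section 4 finds the number field, using entropy arguments related to the fibring inequality of \cite{GGMT} and to the comparison of entropy with Mahler measure in \cite{BV}. Section 5 counts products of elements with unusually few prime factors, following the strategy of \cite{Ford,XZ}.

Besides standard facts on sum sets and the geometry of numbers (see \cite{TVbook}), we use four results.
\begin{itemize}
\item[(T1)] The Szemer\'edi--Trotter Theorem in $\C^2$ \cite{Toth,Zahl}: given $m$ points and $2\le k\le m^{1/2}$, there are $O(m^2/k^3)$ lines containing at least $k$ of them.
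\item[(T2)] Sanders' theorem \cite{San}: if $A,B\subset\C$ and $|A+B|\le K\min(|A|,|B|)$, then $A-A+B-B$ contains a proper progression of rank $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|A|$.
\item[(T3)] A symmetric progression in $\C$ of rank $\rho$ and volume $V$ lies in a symmetric progression $P$ of rank at most $\rho$ such that $P+P$ is proper and $|P|\le\exp(O(\rho^{C}))V$; see \cite{TV}.
\item[(T4)] The prime ideal theorem \cite{LO}: if $F$ has degree $d$ and $\log x\ge Cd\log^2(2|\mathrm{disc}\,F|)$, then
$$\psi_F(x)=x-x^\beta/\beta+O\big(x\exp(-c\sqrt{(\log x)/d})\big).$$
Here $c>0$ is absolute, and the second term is present only if $\zeta_F$ has an exceptional zero $\beta$.
\end{itemize}

\section{Energy bound}

Replacing $B$ by $-B$ and passing to subsets of size $\lfloor n/2\rfloor$, we may work with $S=A-B$, where $A$ and $B$ are \emph{disjoint} sets of a common size, again called $n$. Let $f(X)$ be the probability that $a-b=X$, for uniformly random $a\in A$ and $b\in B$. Note that $f\le1/n$. For $\lambda\ne0$, put
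$$e(\lambda)=\sum_Xf(X)f(\lambda X),\qquad r(\lambda)=|\{W\in S-S:\lambda W\in S-S\}|.$$
Then $e(\lambda)^2$ is the $f$-weighted number of solutions to $XY=X'Y'$ with $X'/X=\lambda$.

\begin{lemma}\label{energy}
If $|\Theta|\le k$, or if $r(\lambda)\le k$ for every $\lambda\in\Theta$, then
$$\sum_{\lambda\in\Theta}e(\lambda)^2\ll n^{-2}\log 2k.$$
\end{lemma}

\begin{proof}
For a line $l$, let $\alpha_l=|l\cap(A\times A)|$ and $\beta_l=|l\cap(B\times B)|$. Summing over the lines of slope $\lambda$, we have $e(\lambda)=n^{-4}\sum\alpha_l\beta_l$. By the Cauchy--Schwarz inequality, $e(\lambda)^2\le n^{-6}\sum\alpha_l^2\beta_l$. By (T1) for $(A\cup B)^2$, each dyadic range of $\alpha_l+\beta_l$ contributes $O(n^4)$ to $\sum\alpha_l^2\beta_l$, over all slopes together.

If $r(\lambda)\le k$ then $\alpha_l,\beta_l\le k$, so there are $O(\log2k)$ ranges. If $|\Theta|\le k$, the lines with $\alpha_l\le n/\sqrt k$ contribute at most $n^4$ in total, and again $O(\log 2k)$ ranges remain.
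\end{proof}

\section{From few products to few sums}

In this section $A$ and $B$ may have different sizes.

\begin{prop}\label{translate}
Let $N$ be large and $L=\log N$. Let $A,B\subset\C$ be disjoint and let $Z\subset\C\setminus\{0\}$, each set having between $1$ and $N$ elements. Then one of the ratios
$$\frac{|(A-b)Z|}{|A||Z|}\quad(b\in B),\qquad\frac{|(a-B)Z|}{|B||Z|}\quad(a\in A)$$
is at least $\exp(-(\log L)^{12})$.
\end{prop}

The two \emph{fibres} of $(a,b,z)\in A\times B\times Z$ are
$$\{a'\in A:(a-b)z\in(a'-b)Z\},\qquad\{b'\in B:(a-b)z\in(a-b')Z\}.$$
Call $(A,B)$ \emph{$(\epsilon,k)$-degenerate} if, for all but a proportion $\epsilon$ of the triples, both fibres have at least $k$ elements.

\begin{lemma}\label{descent}
There is a constant $C$ with the following property. Let $\epsilon\le L^{-C}$ and $k\ge\kappa:=\exp(\log^3(1/\epsilon))$. If $(A,B)$ is $(\epsilon,k)$-degenerate, then there are non-empty $A'\subset A$ and $B'\subset B$ such that $(A',B')$ is $(L^C\epsilon,k/\kappa)$-degenerate, and $|A'|\le|A|^{7/8}$ or $|B'|\le|B|^{7/8}$.
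\end{lemma}

The proposition follows from this. Indeed, the sizes can shrink in this way only $O(\log L)$ times, so $(A,B)$ is not degenerate for $\epsilon=\exp(-(\log L)^3)$ and $k=\exp((\log L)^{11})$. It remains to note that each ratio in the proposition is the mean of the reciprocal of the size of a fibre.

We now prove Lemma \ref{descent}. Since $|A|,|B|\ge\kappa$, any fixed negative power of $|A|$ or $|B|$ is smaller than any fixed power of $\epsilon$.

\subsection{Balls and caps}
Choose a ring homomorphism into $\overline\Q$ which is injective on $A\cup B\cup Z\cup(A-B)Z\cup\{0\}$. This lets us assume that all our numbers lie in a number field. Write $\int dv$ for the sum over its places, weighted by the local degree divided by the global degree. The infinite places have total weight $1$, and $\int\log|X|_v\,dv=0$ for $X\neq0$. Put $\|X\|=\int|\log|X|_v|\,dv$.

At a finite place, let $d_v(x,y)=|x-y|_v$. At an infinite place, take nested square grids in $\C$ with sides $2^{j+\upsilon}$ ($j\in\mathbb Z$), where $\upsilon\in[0,1)$, the orientation and the position at every scale are uniformly random. Let $d_v(x,y)$ be the side of the smallest square containing the images of $x$ and $y$. Then $d_v$ is an ultrametric, and $\log d_v(x,y)-\log|x-y|_v$ has a fixed distribution with exponential tails. From now on, $\int dv$ includes the average over grids. We have
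$$\PP(d_v(x,y)\le e^s)=\chi_v(\log|x-y|_v-s),$$
where $\chi_v$ is non-increasing. It equals $1_{t\le0}$ at finite places and $1_{t\le 0}+O(e^{-|t|})$ at infinite places.

A \emph{ball} at $(v,s)$, where $s\in\mathbb R$, is a class of the relation $d_v\le e^s$ on $A\cup B$. Balls are measured by $dv\,ds$ times counting measure. Let $\mu$ and $\nu$ be the uniform probability measures on $A$ and $B$. The \emph{cap} of a ball is the ball itself if its $(\mu+\nu)$-mass is at most $1$, and its complement otherwise. We call these caps \emph{inner} and \emph{outer} respectively. A cap is \emph{visible} from $b$ if its ball contains $b$.

Let $g(x,y)$ be the measure of the caps containing both $x$ and $y$, and let $o(x)$ be the measure of the outer caps containing $x$. If $s_v$ is the lowest level with an outer cap, then the contributions of $v$ satisfy
$$\log d_v(x,y)-s_v=o_v(x)+o_v(y)-g_v(x,y),$$
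as one checks level by level. The product formula therefore gives a constant $G$ such that
\begin{equation}\label{overlap}
g(x,y)=G+o(x)+o(y)\qquad(x\ne y).
\end{equation}
It also follows that
\begin{equation}\label{diam}
\|(x-b)/(x'-b)\|\ll1+|G|+o(x)+o(x')+o(b).
\end{equation}

\subsection{Restricting a fibre to a cap}
For any random variables $x,T$ and any set $D$,
\begin{equation}\label{trivial}
\PP\big(x\in D,\ \PP(x\in D\mid T)<\eta\big)\le\eta.
\end{equation}
In particular, discarding at most half of $A$ and of $B$ turns an $(O(\epsilon),k)$-degenerate pair into an $(O(\epsilon),\epsilon k)$-degenerate pair.

Fix $b\in B$, a subset $A_1\subset A$, and $\Delta\ge1$ such that $\|(x-b)/(x'-b)\|\le\Delta$ on $A_1$. Choose $(x,z)$ uniformly from $A_1\times Z$. Then choose $z_0\in Z$ with probability proportional to $\exp(-\|z/z_0\|/\Delta)$, as in the exponential mechanism of \cite{MT}. Put
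$$T_0=(b,(x-b)z,z_0),\qquad u_v=\log|x-b|_v,\qquad w_v=\log|z/z_0|_v.$$
Then $x$ is independent of $w$, and $T_0$ determines $u+w$. Since $\PP(\|w\|_1>t\Delta)\le Ne^{-t}$, we have $\|w\|_1\ll L\Delta$ both on average and with probability $1-1/N$. Given $T_0$, the point $x$ is uniformly distributed on the part of the fibre in $A_1$, up to a factor $e^2$.

\begin{lemma}\label{quantile}
Let $T$ be any random variable which determines $T_0$, and let $\eta<1/2$. Then
$$\int\PP\big(x\in D,\ \PP(x\in D\mid T)<\eta\big)\,dD\ll\eta^{1/4}L\Delta,$$
where the integral is over the caps visible from $b$ with $\PP(x\in D)\le\eta^{1/2}$.
\end{lemma}

\begin{proof}
Fix a place and a grid, and put $U=-\log d_v(x,b)$. The visible caps have the form $\{U\ge t\}$ or $\{U<t\}$. We treat the first kind, the second being symmetric. The relevant $t$ lie above a number $t_0$ with $\PP(U>t_0)\le\eta^{1/2}$. Let $q=\inf\{t:\PP(U\ge t\mid T)<\eta\}$. The integral over $t$ is at most $\E(U-\max(q,t_0))^+$.

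Put $W=U+u_v+w_v$. Then $U-q=W-q'$, where $q'$ is determined by $T$. Since $\PP(W\le q'\mid T)\ge1/2$, we have $-q'\le2\E(|W|\mid T)$. Therefore
$$\E(U-\max(q,t_0))^+\le\E\,1_{U>t_0}|W|+2\eta\,\E|W|.$$
Now $w_v$ is independent of $U$. Also, $U+u_v$ vanishes at finite places, and has bounded mean square at infinite places after averaging over grids. Apply the Cauchy--Schwarz inequality to this term, and integrate over $v$.
\end{proof}

We first use this to make $o$ bounded. Let $o_*$ be the least number such that $o\le o_*$ on a quarter of $A$ or on a quarter of $B$, say of $A$. Put $A_1=\{a\in A:o(a)\le o_*\}$ and $\Delta_0=1+|G|+o_*$.

By \eqref{trivial}, for all but a proportion $O(\epsilon)$ of the $b\in B$, the fibre has at least $\epsilon k$ points in $A_1$ with probability at least $1/2$. On this event, the caps $D\ni x$ with $\PP(x\in D\mid T_0)\ge\eta$ or $\PP(x\in D)\ge\eta$ have measure $O(\Delta_0/\eta)$, provided that $\eta\ge\epsilon$. This is because $g(x,x')\ll\Delta_0$ for distinct $x,x'\in A_1$. On the other hand, the inner caps containing $x$ and $b$ have measure at least $G+o(b)$. So Lemma \ref{quantile} and \eqref{diam} give
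$$o(b)\ll\Delta_0/\eta+\eta^{1/4}L(\Delta_0+o(b)).$$
Taking $\eta$ to be a small multiple of $L^{-4}$ yields $o(b)\ll L^4\Delta_0$. With the roles of $A$ and $B$ reversed, the same argument now gives $o(a)\ll L^8\Delta_0$ for all but a proportion $O(\epsilon)$ of $A$.

Discard the exceptional points and update $\mu$ and $\nu$, but keep the same caps. Then $\mu(D)+\nu(D)\le1.01$ for every cap. From now on $A_1=A$, and $\Delta=CL^8\Delta_0$ is an upper bound for $g$, $o$ and \eqref{diam}. Lemma \ref{quantile} now holds for \emph{all} visible caps, since by \eqref{trivial} those with $\mu(D)>\eta^{1/2}$ contribute at most $\eta^{1/2}\int\mu(D)\ll\eta^{1/2}\Delta$.

\subsection{The case of many small caps}
A cap $D$ is \emph{$A$-small} if $\mu(D)<|A|^{-1/8}$, \emph{$B$-small} if $\nu(D)<|B|^{-1/8}$, and \emph{small} if it is either. Attach a rectangle $R_D\subset A\times B$ to the following caps:
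\begin{itemize}
\item if $D$ is inner and small, $R_D=(A\cap D)\times(B\cap D)$;
\item if $D$ is outer and $A$-small, and $\nu(D)\le1/2$, then $R_D=(A\cap D)\times(B\setminus D)$;
\item if $D$ is outer and $B$-small, and $\mu(D)\le1/2$, then $R_D=(A\setminus D)\times(B\cap D)$.
\end{itemize}
A cap of both of the last two kinds is counted twice. Let $\gamma=L^{-100}$, and suppose first that $\int(\mu\times\nu)(R_D)\,dD\ge\gamma^{100}\Delta$.

Each pair $(a,b)$ lies in rectangles of total measure $O(\Delta)$. So the triples with a fibre smaller than $\epsilon k$ contribute $O(\epsilon\Delta)$ to this integral. The same is true of the triples for which restriction to $R_D$ shrinks a fibre by a factor greater than $\epsilon^{-6}$. To see this, use Lemma \ref{quantile} with $\eta=\epsilon^5$ for the sides $A\cap D$ and $B\cap D$, and \eqref{trivial} for the sides $A\setminus D$ and $B\setminus D$. Hence some $R_D$ is $(O(\epsilon\gamma^{-100}),\epsilon^7k)$-degenerate, and Lemma \ref{descent} holds.

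\subsection{The case of few small caps}
Now suppose that $\int(\mu\times\nu)(R_D)<\gamma^{100}\Delta$. We will find the required rectangle by intersecting many caps. Every assertion below also holds with $A$ and $B$ interchanged.

\medskip\noindent\emph{Step 1: large subsets are equidistributed.}
Let $Y\subset A$ with $|Y|\ge|A|^{1/4}$, and let $\mu_Y$ be uniform on $Y$. Let $\tilde\mu_Y(D)$ be $0$ if $D$ is $A$-small and $\mu_Y(D)$ otherwise, and define $\tilde\nu$ similarly. By \eqref{overlap}, the means of $g$ over distinct pairs from $Y$ and from $B$ add up to twice its mean over $Y\times B$. The caps through a given point which are not $A$-small have measure $O(|A|^{1/8}\Delta)$, so the diagonal terms can be restored on these caps at negligible cost. Thus
\begin{equation}\label{hodge}
\int(\tilde\mu_Y-\tilde\nu)^2\le2\int_{\rm small}\mu_Y\nu+\epsilon\Delta.
\end{equation}
Take $Y=A$. A small cap with no rectangle contributes at least $1/4$ to the left integrand and at most $1/8$ to the right one. Such caps therefore have measure $O(\gamma^{100}\Delta)$, and we obtain
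\begin{equation}\label{smallmass}
\int_{\rm small}\mu\nu+\int_{\substack{\rm outer\\ A\text{-small}}}\mu+\int_{\mu(D)>3/4}1\ \ll\ \gamma^{100}\Delta.
\end{equation}
Discard the $x\in A$ for which the integral of $\nu$ over the small caps containing $x$ exceeds $\gamma^{50}\Delta$, and do likewise in $B$. This removes a proportion $O(\gamma^{50})$ of the points. Write $\mu_0$ for the old measure on $A$, update $\mu$ and $\nu$, and keep the old meaning of ``small''. Then \eqref{smallmass} persists with $4/5$ in place of $3/4$, and the right side of \eqref{hodge} is $O(\gamma^{50}\Delta)$ for every $Y$.

Let $\psi$ be a real function supported on caps which are not $A$-small, with $\|\psi\|_2^2\ll L\Delta$. Then all but $2|A|^{1/4}$ points $x\in A$ satisfy
\begin{equation}\label{flat}
\Big|\int\psi(D)\big(1_D(x)-\mu(D)\big)\,dD\Big|\le\gamma^{24}\Delta.
\end{equation}
Otherwise, take $Y$ to be the exceptions of one sign, and apply the Cauchy--Schwarz inequality.

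\medskip\noindent\emph{Step 2: each fibre consists of a few tight clusters.}
Call a ball, or its cap, \emph{balanced} if both it and its complement have $\mu_0$-mass at least $|A|^{-1/8}$. By \eqref{smallmass},
\begin{equation}\label{unbal}
\E_{b}\int_{\substack{\text{unbalanced}\\ \text{visible from }b}}\mu(D)\ll\gamma^{100}\Delta.
\end{equation}
Fix $b$. Let $p(v,s)$ be the probability, over the grid, that the ball through $b$ at $(v,s)$ is balanced. At finite places $p\in\{0,1\}$. At infinite places,
$$p=1_{[s^-,s^+]}+O(e^{-|s-s^-|}+e^{-|s-s^+|}),$$
where $s^\pm$ are the upper and lower $|A|^{-1/8}$-quantiles of $u_v$ under $\mu_0$. So $\Omega=\{(v,s):p\ge\gamma^2\}$ satisfies $\int_{\Omega^c}p\le\gamma$ and $\int_\Omega(1-p)\ll\log L$.

On the balls $D\ni b$ with $(v,s)\in\Omega$, define
$$\phi_x=\mu(D)-1_D(x),\qquad\psi_w=\frac{w_v}{|w_v|+|s-m_v|},\quad\text{where }m_v=\E_xu_v.$$
Then $\|\phi_x\|_2^2\ll\Delta$ and $\|\psi_w\|_2^2\le2\|w\|_1$. Call $x$ \emph{ordinary} if the part of $\phi_x$ on unbalanced balls has norm at most $\epsilon$. That part has mean square norm $O(|A|^{-1/8}\log L)$, so all but a proportion $\epsilon$ of the points are ordinary. By \eqref{flat}, whenever $\|\psi\|_2^2\ll L\Delta$, at most $2|A|^{1/4}$ ordinary points have $|\langle\phi_x,\psi\rangle|>\gamma^{20}\Delta$.

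Call ordinary points $x,x'$ \emph{neighbours} if $\langle\phi_x,\phi_{x'}\rangle>\gamma^{20}\Delta$. Each has at most $2|A|^{1/4}$ neighbours. Call $(x,w)$ \emph{typical} if $x$ is ordinary, $\|w\|_1\le CL\Delta$, and $|\langle\phi_y,\psi_w\rangle|\le\gamma^{20}\Delta$ whenever $y$ is $x$ or a neighbour of $x$. As $x$ and $w$ are independent, this holds with probability $1-O(\epsilon)$. Define a pseudometric by
$$\mathrm{dist}(x,x')=\int_\Omega|\chi_v(u_v-s)-\chi_v(u'_v-s)|.$$

Suppose that $(x,w)$ and $(x',w')$ are typical, have the same $T_0$, and satisfy $\mathrm{dist}(x,x')\ge\gamma\Delta$. Since $u-u'=w'-w$, monotonicity gives
$$\langle\phi_x-\phi_{x'},\psi_{w'}-\psi_w\rangle=\int_\Omega|\chi_v(u_v-s)-\chi_v(u_v'-s)|\,|\psi_{w'}-\psi_w|.$$
Let $W_v=|u_v-m_v|+|u'_v-m_v|+|w_v|+|w'_v|+1_{v\mid\infty}$, so that $\int W_v\ll L\Delta$. Remove the places with $|u_v-u_v'|<\gamma^2W_v$, and the levels with $|s-m_v|\notin[\gamma^2W_v,\gamma^{-2}W_v]$. These contribute $O(\gamma^2L\Delta)$ to the distance, and on the rest $|\psi_{w'}-\psi_w|\ge\gamma^4/4$. Consequently
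$$\langle\phi_x,\psi_{w'}\rangle+\langle\phi_{x'},\psi_w\rangle\ge\gamma^6\Delta.$$
In particular, $x$ and $x'$ are not neighbours.

Suppose that $m\geq2$ typical pairs with the same $T_0$ are mutually $\gamma\Delta$-separated. Then one of their $\psi_w$ has inner product at least $\gamma^6\Delta/2$ with at least $(m-1)/2$ of the $\phi_{x'}$. The Cauchy--Schwarz inequality gives $\gamma^{12}\ll L(\gamma^{20}+1/m)$, so $m\le\gamma^{-13}$.

We may therefore split the typical pairs with a given $T_0$ into at most $\gamma^{-13}$ \emph{clusters} of diameter at most $2\gamma\Delta$. Let $T$ record $T_0$ and the cluster, the atypical pairs forming one further class. With probability $1-O(\epsilon)$, the law of $x$ given $T$ is supported on a cluster and has atoms $O(\epsilon^{-4}/k)$.

Now let $b$ be random too, and let $x'$ be a conditionally independent copy of $x$ given $T$. Then $\PP(x=x')\ll\epsilon$. The integral defining $\mathrm{dist}$, when taken over all $(v,s)$, equals $\|u-u'\|_1$. So \eqref{unbal} gives
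\begin{equation}\label{tight}
\E\|u-u'\|_1\ll\gamma\Delta.
\end{equation}

\medskip\noindent\emph{Step 3: $\gamma\Delta\gg1$.}
This step is in the spirit of Bilu's equidistribution theorem \cite{Bilu}. For $x\ne x'$, the quantity $\log|x-x'|_v-(u_v+u'_v)/2$ has integral zero. At finite places it is at most $|u_v-u_v'|$. At an infinite place, write $x-b=e^{u_v}\omega$ with $|\omega|=1$. The quantity then equals $\frac12\log(2\cosh(u_v-u_v')-2\,\mathrm{Re}\,\omega\overline{\omega'})$, which for a small constant $t>0$ is at most
$$\log|1-e^{-t}\omega\overline{\omega'}|+t+t^{-2}|u_v-u'_v|.$$
Expanding the logarithm shows that its mean given $T$ is at most $-e^{-t}|\E(\omega\mid T)|^2$. By \eqref{tight} and Jensen's inequality,
$$\int_{v\mid\infty}\E|\E(\omega\mid b)|^2\ll t+t^{-2}\gamma\Delta.$$
By symmetry, the same holds for $\E(\omega\mid x)$.

However, $\E|\E(\omega\mid b)|+\E|\E(\omega\mid x)|\gg1$ at every infinite place. To see this, rotate so that $\E|\mathrm{Re}\,\omega|\ge1/2$, and put $J(y)=(\mu+\nu)\{y':\mathrm{Re}\,y'\le\mathrm{Re}\,y\}$. Then $J(x)-J(b)$ has the sign of $\mathrm{Re}\,\omega$, and $\PP(0<|J(x)-J(b)|\le1/8)\le1/4$. Hence $\E[(J(x)-J(b))\,\mathrm{Re}\,\omega]\ge1/32$, which proves the assertion because $0\le J\le2$. Taking $t$ small enough, we conclude that $\gamma\Delta\gg1$.

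The probability that the ball through $b$ at $(v,s)$ separates $x$ from $x'$ is at most $|\chi_v(u_v-s)-\chi_v(u_v'-s)|+O(1_{v\mid\infty}e^{-|u_v-s|})$. It follows that
\begin{equation}\label{separate}
\begin{gathered}
\text{the balanced balls through $b$ which separate two}\\
\text{given points of a cluster have measure $O(\gamma\Delta)$.}
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 4: the outer caps are negligible.}
By \eqref{overlap}, we have $g(x,x')-g(x,b)-o(x')+o(b)=0$ for $x\ne x'$. A cap contributes negatively to this expression only if it is visible from $b$ and separates $x$ from $x'$. By \eqref{unbal} and \eqref{separate}, such caps have expected measure $O(\gamma\Delta)$.

An outer cap containing $b$, but neither $x$ nor $x'$, contributes $1$. Moreover $\PP(x,x'\notin D\mid b)\ge(1-\mu(D))^2$. Using \eqref{smallmass}, we get $\E_bo(b)\ll\gamma\Delta$. The same holds on $A$, and so $o_*\ll\gamma\Delta$.

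Together with Step 3, this shows that $|G|\ge\Delta_0/2$. Since $g\ge0$, the number $G$ is positive. Thus $\Delta\ll L^8G$.

\medskip\noindent\emph{Step 5: intersecting caps.}
Let $A_2$ and $B_2$ consist of the points with $o\le\gamma^{1/2}G$, which are almost all of the points. Call a cap \emph{admissible} if it is inner and balanced for both $A$ and $B$. Let $\Phi(x,b)$ be the measure of the admissible caps containing $x$ and $b$. By \eqref{overlap} and \eqref{smallmass}, we have $\Phi\le(1+2\gamma^{1/2})G$ on all of $A_2\times B_2$, and $\Phi\ge(1-\gamma^{1/2})G$ on most of it.

Let $t=\lceil10L\rceil$. To admissible caps $D_1,\dots,D_t$, attach $A'=A_2\cap\bigcap D_i$ and $B'=B_2\cap\bigcap D_i$. Choose the tuple of caps with density proportional to $|A'||B'|$, and then choose $(x,b,z)$ uniformly from $A'\times B'\times Z$. It suffices to show that, with probability $1-O(\epsilon)$, we have $|A'|\le|A|^{7/8}$ and both restricted fibres have size at least $k/\kappa$.

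The law of $(x,b)$ is proportional to $\Phi^t$ on $A_2\times B_2$. It is thus $O(1)$ times the uniform law, and it gives mass $O(2^{-t})$ to $\{\Phi<G/2\}$. We may therefore choose $(x,b,z)$ uniformly instead, sample the $D_i$ independently among the admissible caps containing $x$ and $b$, and consider only the event that $(x,b)\in A_2\times B_2$ and $\Phi\ge G/2$.

Apply \eqref{flat} to the indicator of the admissible caps containing $x$ and $b$. Together with \eqref{smallmass}, it shows that all but $2|A|^{1/4}$ points of $A$ lie in $D_i$ with probability at most $9/10$. So $\E|A'|\le3|A|^{1/4}$, which deals with the size of $A'$.

For the fibre, let $T$ also record whether $x\in A_2$. By \eqref{trivial}, this increases the atoms by a factor at most $1/\epsilon$, with probability $1-O(\epsilon)$. Put $T_i=(T,D_1,\dots,D_i)$, and let $p_i$ be the mass of $D_i$ under the law of $x$ given $T_{i-1}$. By \eqref{separate}, $\Phi(\cdot,b)^t$ varies by only a bounded factor on the cluster. So the law of $x$ given $T_t$, which is supported on the restricted fibre, has atoms $O(\epsilon^{-5}k^{-1}\prod p_i^{-1})$.

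Lemma \ref{quantile}, applied to each $T_{i-1}$, shows that all $p_i\ge\epsilon^5$ with probability $1-O(\epsilon)$. By \eqref{separate}, $\E(1-p_i\mid T_{i-1})\ll\gamma L^8$, and so $\PP(p_i<1-1/t\mid T_{i-1})\le1/(10t)$. Hence, with probability $1-O(\epsilon)$, at most $\log(1/\epsilon)$ indices have $p_i<1-1/t$. Then $\prod p_i\gg\exp(-5\log^2(1/\epsilon))$, and the restricted fibre has at least $k/\kappa$ elements. The other fibre is handled in the same way. This proves Lemma \ref{descent}, and with it Proposition \ref{translate}. \qed

\section{Proof of Theorem \ref{structure}}

We return to the notation of Section 2, and put $\ell=\log\log n$. In view of the reduction made there, it is enough to find a set of the form \eqref{core} with $f$-mass at least $1/2$.

We use parameters $K_i\approx\exp(\ell^{c_i})$ for $i=1,2,3$. Each $K_i$ is a power of two, and each constant $c_i$ is large in terms of the previous ones. The constant in Theorem \ref{structure} is larger still. Write $U\lesssim V$ if $U\le\exp((\log K_2)^{O(1)})V$, with an implied constant independent of $c_3$.

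Proposition \ref{translate}, with $Z=S$, gives $|S|\le n\exp(\ell^{O(1)})$. By (T2), the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma, there is a proper progression
$$Q=\Big\{\sum_{i\le\rho}x_i\xi_i:0\le x_i<L_i\Big\},\qquad\rho\le\log K_1,\quad n/K_1\le|Q|\le K_1n,$$
such that $S$ and $S-S$ are each covered by $K_1$ translates of $Q$. We may take $L_1\ge L_2\ge\cdots$ to be powers of two, and dilate so that $\xi_1=1$.

\subsection{Popular ratios are algebraic}
By (T1), a direct product of $m$ points satisfies
\begin{equation}\label{cubes}
\sum_l(\text{number of points on }l)^3\ll m|\LL|+m^2\log2m,
\end{equation}
where $l$ ranges over the lines with slope in a set $\LL\subset\C\setminus\{0\}$. The injection $(x+\lambda y,W)\mapsto(x+\lambda W,y-W)$ shows that $|Q+\lambda Q|\,r(\lambda)\le|Q+S-S|^2$. Combining this with \eqref{cubes} for $Q\times Q$, we get
\begin{equation}\label{popular}
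|Q+\lambda Q|\le K_1^{O(1)}\frac{n^2}{r(\lambda)},\qquad|\{\lambda:r(\lambda)\ge k\}|\le K_1^{O(1)}\frac{n^2}{k^2}\quad(k\ge K_2).
\end{equation}

For $\lambda$ in a number field $F$ of degree $d$, let $H_F(\lambda)$ be its multiplicative height relative to $F$. This is the Mahler measure $\mathrm M(\lambda)$ when $F=\Q(\lambda)$. We have
\begin{equation}\label{northcott}
|\{\lambda\in F:H_F(\lambda)\le H\}|\le C^dH^2.
\end{equation}
Indeed, by the product formula, these numbers are $C^{-d}H^{-2}$-separated on the projective line under a real embedding, and $C^{-d}H^{-1}$-separated under a complex one.

The next lemma treats near equality in the second bound of \eqref{popular}.

\begin{lemma}\label{algebraic}
Let $M\ge K_2$ be a power of two, and let $hk=n$, with $h\ge K_2$ and $k\ge M^{10\rho}$. Suppose that $|\LL|\ge h^2/K_1$, and that $r(\lambda)\ge k$ on $\LL$. Then at least a tenth of the $\lambda\in\LL$ are algebraic of degree at most $2\rho$ and satisfy
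$$\mathrm M(\lambda)\le hK_1^{O(1+\log h/\log M)},\qquad\Q(\lambda)=\Q(\xi_i:L_i\ge M).$$
Moreover, the $\xi_i$ with $L_i\ge M$ have absolute logarithmic height $O(\rho\log n)$.
\end{lemma}

\begin{proof}
Let $X_0,X_1,\dots$ be independent and uniform on $Q$, and let $U_t=\sum_{j\le t}M^jX_j$. Primes denote independent copies, and $\HH$ denotes entropy. Put
$$c_t(\lambda)=\HH(U_t+\lambda U_t')-\HH(U_t)\ge0.$$
We claim that, on average over any subset of $\LL$ of size at least $|\LL|/10$,
\begin{equation}\label{cost}
c_t(\lambda)\le\log h+O((t+1)\log K_1).
\end{equation}
For $t=0$, this follows from \eqref{popular}. Let $t\ge1$ and $Y=X_0+\lambda X_0'$. The chain rule gives
\begin{align*}
c_t-c_{t-1}&=c_0+\HH(X_0\mid U_t)-\HH(Y\mid U_t+\lambda U'_t)\\
&\le c_0+\HH(X_0\mid U_t)-\HH(Y\mid U_t,U_t')\\
&=c_0-\HH(X_0\mid U_t)+\HH(X_0\mid Y,U_t,U_t').
\end{align*}
Define $j$ so that the conditional probability of the value of $X_0$, given $U_t$, lies in $(2^{-j-1},2^{-j}]$, and define $j'$ similarly. These variables have entropy $O(\ell)$. Given $U_t,U_t',j,j'$, the pair $(X_0,X_0')$ is uniform, up to a factor $4$, on a direct product of $O(2^{j+j'})$ points. By \eqref{cubes} and Jensen's inequality, the average of $\HH(X_0\mid Y,U_t,U'_t)$ over $\lambda$ is at most
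$$\tfrac12\,\E\log\max(1,2^{j+j'}/h^2)+O(\log K_1).$$
For each value of $U_t$, only $O(h)$ values of $X_0$ have $2^j<h$. Fixing $X_2,\dots,X_t$, we see that
$$\PP(2^j<h)\ll h(M+1)^\rho/|Q|\le1/\log n.$$
The average is thus at most $\HH(X_0\mid U_t)-\log h+O(\log K_1)$, and \eqref{cost} follows by induction.

Suppose that $m_0=1$, and that each of $m_1,\dots,m_s$ is an earlier $m_j$ multiplied by some $\lambda$ with $c_t(\lambda)\le c$. For independent variables, we have $\HH(X+Y+Z)-\HH(X+Y)\le\HH(Y+Z)-\HH(Y)$; see \cite{KV}. Hence independent copies of $U_t$ satisfy
\begin{equation}\label{growth}
\HH\Big(\sum_{j\le s}m_jU_t^{(j)}\Big)\le\HH(U_t)+sc,\qquad\HH(U_t)\le\log|Q|+\rho(t+1)\log M.
\end{equation}
Reducing coordinates modulo $M$ shows that $U_t$ has an independent summand $\sum_{L_i\ge M}a_i\xi_i$, where the $a_i$ are independent uniform integers in $[0,M^{t+1})$. The range may be replaced by $[0,R)$ for any smaller power of two $R$.

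First take $t$ very large. By Markov's inequality, half of $\LL$ has $c_t\ll t\log K_1$. If this half generated a $\Q$-algebra of dimension greater than $2\rho$, we could choose $m_0,\dots,m_{2\rho}$ linearly independent over $\Q$. The first entropy in \eqref{growth} would then be at least $(2\rho+1)t\log M$, which is impossible. So this half lies in a number field of degree at most $2\rho$. Applying \eqref{northcott} to its at most $4^\rho$ subfields, we retain a quarter of $\LL$ on which $\mathrm M(\lambda)\ge h^{0.9}$.

Next, take the least $t\geq0$ with $M^{t+1}\ge h^3$. By \eqref{cost}, at least a tenth of $\LL$ lies in this quarter and satisfies $c_t(\lambda)\le c$, where
$$c=\log h+O((1+\log h/\log M)\log K_1)\le1.1\log h.$$
Fix such a $\lambda$, and take $m_j=\lambda^j$.

Choose $R\in[e^{c+1},2e^{c+1}]$ and $s=\lceil\HH(U_t)\rceil\ll\rho\log n$. By \eqref{growth}, the sums $\sum_{j\le s}a_j\lambda^j$ with $0\le a_j<R$ are not all distinct. So $\mathrm M(\lambda)\le(s+1)R$, which is the stated bound.

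Now choose $R\in[h^{0.7},2h^{0.7}]$ and $s=\lceil4\HH(U_t)/\log h\rceil$, and let $L_i\ge M$ with $i\ne1$. Using both $\xi_1=1$ and $\xi_i$ in \eqref{growth}, we get a relation $p(\lambda)+\xi_iq(\lambda)=0$. Here $p$ and $q$ are integer polynomials, not both zero, with degree at most $s$ and coefficients smaller than $R$ in modulus. No such non-zero polynomial vanishes at $\lambda$, since $\mathrm M(\lambda)\ge h^{0.9}$. So $\xi_i\in\Q(\lambda)$, and its logarithmic height is $O(s\log h)=O(\rho\log n)$.

Finally, let $Q_M$ be the part of $Q$ spanned by the directions with $L_i\ge M$. Then $K_1M^\rho$ translates of $Q_M$ cover $S-S$. By the pigeonhole principle,
\begin{equation}\label{quotient}
r(\lambda)\ge M^{10\rho}\quad\Longrightarrow\quad\lambda\in(Q_M-Q_M)/(Q_M-Q_M).
\end{equation}
This gives the reverse inclusion of fields.
\end{proof}

Call $\lambda$ \emph{intermediate} if $K_3\le r(\lambda)\le n/K_3$. By Lemma \ref{energy} and \eqref{popular}, the other ratios contribute $O(n^{-2}\log K_3)$ to $\sum e(\lambda)^2$. For $S'\subset S$, write
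$$r'(\lambda)=|\{X\in S':\lambda X\in S'\}|\le r(\lambda).$$
The hypothesis of Theorem \ref{structure} implies that
\begin{equation}\label{middle}
\sum_{\lambda\ \rm intermediate}r'(\lambda)^2\ge n^2\qquad\text{whenever }f(S')\ge1/4.
\end{equation}
Indeed, otherwise the Cauchy--Schwarz inequality would give $|S'S'|\gg n^2/\log K_3$. By \eqref{popular}, the terms with $r'<K_3^{1/2}$ are negligible. A dyadic decomposition now gives $h$, $k$ and $\LL$ such that
\begin{equation}\label{family}
hk=n,\qquad|\LL|\gg h^2/\log^2n,\qquad k\le r'(\lambda)\le2k\quad(\lambda\in\LL),
\end{equation}
with $h,k\ge K_3^{1/2}$. Apply Lemma \ref{algebraic} with $S'=S$ and $M=K_2$. It shows that
$$F:=\Q(\xi_i:L_i\ge K_2)$$
has degree $d\le2\rho$, and that the elements of $Q_0:=Q_{K_2}$ have logarithmic height $O(\rho^2\log n)$.

\subsection{A divisor bound}
Split the translates of $Q$ which cover $S$ into $\lesssim1$ translates $t+Q_0$, and assign each point of $S$ to one of them. Call a translate, and its points, \emph{tame} if $t\in F$ and $t$ has logarithmic height at most $C\rho^2\log n$.

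Suppose that two different intermediate ratios each carry a point of $t+Q_0$ into $t'+Q_0$. Solving two linear equations and using \eqref{quotient}, we find that both translates are tame. So only $\lesssim1$ terms of \eqref{middle} involve points which are not tame, and these terms are negligible.

For tame $t$, let $\fa_t$ be the fractional ideal generated by $t$ and $Q_0$. Let $m=\lceil\sqrt{\log K_2}\rceil$. We claim that a random $X\in t+Q_0$ is zero, or has at most $m^2$ primes $\fp$ dividing $X\fa_t^{-1}$, with probability at least $1-K_1^{-3}$. For $\fp$ above $p$, this divisibility either is impossible or imposes a non-trivial congruence modulo $p$ on the coordinates of $X$. There are four kinds of prime.
\begin{itemize}
\item For $p\le K_2^{1/m}$, the coordinates are equidistributed modulo any product of $m$ such $p$, up to a factor $2^\rho$. So $m$ different $p$ occur with probability at most $2^\rho(Cd\ell)^m/m!$.
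\item Among the other $\fp$, there are $O(\rho^3\log n)$ which divide $\fa_t^{-1}$. Each occurs with probability at most $2K_2^{-1/m}$.
\item For the remaining $\fp$, the congruence involves $x_1$. If $p\le L_1^{1/m}$, we argue as in the first case, using $x_1$ alone.
\item At most $O(m\rho^4)$ primes with $p>L_1^{1/m}$ occur, by the bound on the height of $X$.
\end{itemize}
This proves the claim. Delete the tame points of $S$ with more than $m^2$ such primes. There are at most $n/10$ of them, so the remaining set $S_1$ has $f(S_1)\ge9/10$.

The \emph{hull} of $X,X'\in F^*$ is the box
$$\{W\in\fa:|\sigma W|\le2^{j_\sigma}\text{ for all embeddings }\sigma\},$$
where $\fa=(X,X')$ and $j_\sigma=\lceil\log_2\max(|\sigma X|,|\sigma X'|)\rceil$. We identify a hull with these data. Its \emph{volume} $V=\prod_\sigma2^{j_\sigma}/\Nm\fa$ lies between $H_F(X'/X)$ and $2^dH_F(X'/X)$. Non-zero elements of $\fa$ have norm at least $\Nm\fa$. So the first minimum of the box is at least $V^{-1/d}$, and the box has at most $C^dV$ points.

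A tame $X\in S_1$ forms only $\lesssim1$ different hulls with tame points $X'$. Indeed, each $j_\sigma$ has $O(\rho^3\log n)$ possible values. Also, for $X\in t+Q_0$ and $X'\in t'+Q_0$, a comparison of valuations shows that $(X,X')(\fa_t+\fa_{t'})^{-1}$ divides $X\fa_t^{-1}$, which has $\lesssim1$ divisors.

\subsection{Finding the box}
Let $S'\subset S_1$ have $f(S')\ge1/4$, and keep only its tame points. We still have \eqref{family}, which gives $\gtrsim nh$ pairs $(X,\lambda X)$ in $S'$ with $\lambda\in\LL$. Call a hull \emph{full} if some $X\in S'$ forms it with at least $h/K'$ points of $S'$, for a sufficiently large $K'\lesssim1$. By the divisor bound, at least half of the pairs have full hulls, and there are $\lesssim k$ full hulls.

We first arrange that $k$ is large. Suppose that $k<\sqrt n$. There are $\gg n^2/\log^2n$ choices of two pairs $(X,\lambda X)$ and $(\mu X,\mu\lambda X)$ with full hulls. The two hulls determine the ideal $(\mu)$, and each $|\sigma\mu|$ up to a factor $2$. This leaves $C^d$ possibilities, so $\mu$ takes $\lesssim k^2$ values in all.

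Each $\mu$ accounts for at most $\min(r'(\mu)^2,2k|\LL|)$ of the choices. By \eqref{popular}, the $\mu$ with $r'(\mu)<n^{1/3}$ or $r'(\mu)>n/K_3^{1/8}$ are therefore negligible. A dyadic decomposition of the others gives a new family satisfying \eqref{family}, with $\log^3 n$ in place of $\log^2n$. So in every case we may assume that $k\ge n^{1/3}$ and $h\ge K_3^{1/8}$.

Apply Lemma \ref{algebraic} with $M=K_2$, and then again, to the ratios it supplies, with $M\approx k^{1/(10\rho)}$. After shrinking $\LL$ by a constant factor, we have $H_F(\lambda)\lesssim h$ on $\LL$. Each hull now accounts for $\lesssim h^2$ pairs. Hence there are $\gtrsim k$ full hulls, each having volume $\lesssim h$ and containing $\gtrsim h$ points of $S'$.

Put $R=\lfloor h^{1/d}\rfloor$, which exceeds every quantity that is $\lesssim1$. A symmetric convex body with successive minima $\tau_i$ has at most $d^{O(d)}\prod(1+2/\tau_i)$ lattice points. It follows that all the minima of one of our hulls are $\lesssim1/R$. So $\fa$ contains linearly independent $\beta_1,\dots,\beta_d$ with $|\sigma\beta_i|\lesssim2^{j_\sigma}/R$. Their determinant gives
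$$|\mathrm{disc}\,F|\lesssim1.$$
By Minkowski's second theorem, we can fix a basis $\theta_1,\dots,\theta_d$ of $\OO_F$ of house $\lesssim1$. The house of an element and its largest coordinate are then comparable, in the sense of $\lesssim$.

Also, $\beta_1\OO_F$ has index $\lesssim1$ in $\fa$, and $|\sigma\beta_1|\gtrsim2^{j_\sigma}/R$ for all $\sigma$. So the hull lies in a set $\beta\OO(K''R)$ with $K''\lesssim1$. Such a set has $\lesssim h$ points, and by the divisor bound it contains $\lesssim1$ full hulls. We have thus found $\gtrsim k$ numbers $\beta\in F^*$ with
\begin{equation}\label{dense}
|S'\cap\beta\OO(K''R)|\gtrsim R^d.
\end{equation}

Fix such a $\beta$ and an index $i$. By the pigeonhole principle, there is a symmetric set $E\ni0$ of $\gtrsim R$ integers, all of modulus $\lesssim R$, with $E\beta\theta_i\subset Q-Q$. Its greatest common divisor $q_i$ is $\lesssim1$. Modulo $\max E$, the set $E$ generates the multiples of $q_i$ and has density $\gtrsim1$, so it generates them in $\lesssim1$ steps. Hence every multiple of $q_i$ of modulus $\lesssim R$ is a sum of $\lesssim1$ elements of $E$.

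Put $q=\prod q_i$. Then all the numbers $mq\beta\theta_i$ with $|m|\le R$ lie in the $K'''$-fold sum set of $Q-Q$, for a fixed $K'''\lesssim1$. By (T3), this sum set lies in a progression $P=\{\sum x_j\eta_j:|x_j|\le N_j\}$, where $N_1\ge N_2\ge\cdots$, $|P|\lesssim n$ and $P+P$ is proper. Note that $P$ does not depend on $S'$.

Let $P_R$ be the progression with sides $\lfloor N_j/R\rfloor$. Since $P+P$ is proper, we have $q\beta\theta_i\in P_R$ for all $i$. These $d$ numbers are linearly independent over $\Q$, so $N_d\ge R$. As $\beta$ varies, we also get $|P_R|\gtrsim k\gtrsim|P|/R^d$, which forces $N_j<R$ for $j>d$. Hence $\eta_1,\dots,\eta_d$ span a lattice $\Lambda\subset F$ of rank $d$. The set $P_R$ consists of the points of $\Lambda$ in a parallelepiped, and $|P_R|\lesssim k$.

The set $\{W:W\theta_i\in P_R\text{ for all }i\}$ consists of $\gtrsim k$ lattice points in a symmetric convex body of dimension $d$. So it contains some $w\ne0$ together with $mw$, for an integer $m\gtrsim k^{1/d}$. The convex hull of $P_R$ has volume $\lesssim k\,\mathrm{covol}(\Lambda)$, and contains the cross-polytope with vertices $\pm mw\theta_i$. Comparing volumes, we find that $[\Lambda:w\OO_F]\lesssim1$, and that $P_R$ lies in a dilate of this cross-polytope by a factor $\lesssim1$. Therefore, for some integer $q_0\lesssim1$,
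$$q_0\eta_j/w\in\OO_F\quad\text{and}\quad\mathrm{house}(N_j\eta_j/w)\lesssim n^{1/d}\qquad(j\le d).$$

This is a statement about $P$ alone, so we may fix one $w$ and one $q_0$ for all $S'$. Since $q\beta\theta_i\in P_R$ for all $i$, every set $\beta\OO(K''R)$ in \eqref{dense} lies in the set \eqref{core}, with $K=K_3$. We have shown that every $S'\subset S_1$ with $f(S')\ge1/4$ meets \eqref{core}. So \eqref{core} has $f$-mass at least $9/10-1/4>1/2$, as required. \qed

\section{Proof of Theorem \ref{main}}

We may assume that the conclusion of Theorem \ref{structure} holds for $A-B$, and dilate so that $w=1$. In this section, $U\lesssim V$ means that $U\le\exp((\log K)^{O(1)})V$. Fix a basis $\theta_i$ of $\OO_F$ of house $\lesssim1$. The set \eqref{core} lies in a disjoint union $\Pi$ of $\lesssim1$ sets
$$c+\Big\{\sum m_i\theta_i:|m_i|\le R\Big\},\qquad n^{1/d}\le R\lesssim n^{1/d},$$
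where each $c$ has denominator at most $K$ and house $\lesssim1$. Thus $f(\Pi)\ge1/10$.

For a large constant $c_0$, put
$$y_0=\exp(\ell^{c_0}),\quad W=\exp(\log^2y_0),\quad y=W^{20},\quad z=n^{1/\ell^3}.$$
Call a prime ideal \emph{small} if it lies above a rational prime $p\le y_0$. Call the others \emph{medium} if their norm is at most $z$, and \emph{large} otherwise. The exceptional term in (T4) only reduces the number of primes, so partial summation gives
\begin{equation}\label{pit}
\sum_{e^j<\Nm\fp\le e^{j+1}}\frac1{\Nm\fp-1}\le\log\Big(1+\frac1j\Big)+O(j^{-3})\le\frac1j\qquad(j\ge\tfrac12\log y_0).
\end{equation}

\subsection{The prime factors of a sum}
The set $S$ may be very sparse in $\Pi$. Nevertheless, its elements have the expected prime factors.

Call $G\colon F\to[0,\infty)$ a \emph{weight} if it is an integral of additive characters against a measure of total variation at most $1$. By Parseval's identity, $nf=n^{-1}1_A*1_{-B}$ is a weight. So is $X\mapsto n^2f(X)f(\lambda X)$, for any $\lambda$.

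Given a set $\mathcal P$ of medium primes, let $\mathcal P(X)$ be the set of those which divide $X$. Let $\pi_{\mathcal P}$ be the law of the random set which contains each $\fp\in\mathcal P$ independently with probability $1/\Nm\fp$.

\begin{lemma}\label{sieve}
Let $G$ be a weight, and suppose that all primes in $\mathcal P$ have norm at least $y_1\in[y_0,z]$. Then
$$\sum_{\fq}\ \sum_{|\cS|\le\ell^2}\Big|\sum_{\substack{X\in\Pi,\ \fq\mid X\\ \mathcal P(X)=\cS}}G(X)-\frac{\pi_{\mathcal P}(\cS)}{\Nm\fq}G(\Pi)\Big|\le e^{-\ell^2}G(\Pi)+\frac n{\sqrt{y_1}},$$
where $\fq$ ranges over $\OO_F$ and the large primes of norm at most $n^{1/10}$.
\end{lemma}

\begin{proof}
Use inclusion--exclusion, truncated after $\lceil\ell^2\rceil$ steps. By \eqref{pit}, $\sum_{\mathcal P}1/\Nm\fp\le\ell$. So the Bonferroni inequalities give the first error term, together with the remainders
$$r_I=\sum_{X\in\Pi}G(X)\big(1_{I\mid X}-1/\Nm I\big).$$
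Here $I$ is squarefree, $\Nm I\le n^{1/5}$, and each $I$ occurs $\lesssim1$ times.

Expand $1_{I\mid X}$ in the characters $\chi$ of $\OO_F/I$. A given $\chi\ne0$ occurs only when $I$ is divisible by its conductor, so its total coefficient $\sum1/\Nm I$ is $\lesssim1/y_1$. Using our basis, identify the characters of $\OO_F$ with points of $(\mathbb R/\mathbb Z)^d$. Since $G$ is a weight,
$$\sum_I|r_I|\lesssim\frac1{y_1}\sup_\xi\sum_\chi\prod_{i\le d}\min\big(R,\|\xi_i+\chi_i\|_{\mathbb R/\mathbb Z}^{-1}\big).$$

The $\chi$ which occur are $1/R$-separated. Indeed, $\chi-\chi'$ is trivial on an ideal of norm at most $n^{2/5}$. By Minkowski's theorem, this ideal contains some $\alpha\ne0$ of house $\lesssim n^{2/(5d)}$. The linearly independent elements $\alpha\theta_i$ have coordinates smaller than $R/d$. A real linear form with coefficients at most $1/R$ in modulus, which is integral on these elements, must therefore vanish.

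Hence the sum over $\chi$ is at most $(CR\log R)^d\lesssim n$, and the lemma follows.
\end{proof}

Let $\pi$ be the law $\pi_{\mathcal P}$ for the primes with norm in $(y,z]$. Write $\Nm\cS=\prod_{\fp\in\cS}\Nm\fp$, and fix a large constant $C_1$. Let $\mathcal G$ consist of the pairs $(\cS,\cT)$ of sets of such primes for which $|\cS|+|\cT|\le2\ell$, and at most $\ell^4$ choices of $\cS'\subset\cS$ and $\cT'\subset\cT$ satisfy
$$|\log\Nm\cS'-\log\Nm\cT'|\le C_1\log W.$$

\begin{lemma}\label{poisson}
We have $g:=(\pi\times\pi)(\mathcal G)\gg(\log n)^{-\delta}\ell^{-3/2}$.
\end{lemma}

\begin{proof}
Replace each prime by the integer $j$ with $e^j<\Nm\fp\le e^{j+1}$. This only widens the window to $O(J)$, where $J=\lfloor\log y\rfloor$. Membership of $\mathcal G$ is preserved when primes are deleted. So by \eqref{pit}, we may replace $\cS$ and $\cT$ by independent Poisson processes of intensity $1/j$ on $J\le j\le\log z$.

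Let $T=\sum1/j\le\ell$ and $m=\lfloor T/\log2\rfloor$. By Stirling's formula, there are exactly $m$ points in total with probability
$$e^{-2T}(2T)^m/m!\gg e^{-\delta T}T^{-1/2}.$$
Condition on this event. The points are then independent, with law $1/(Tj)$. By Daniels' formula \cite{Dan}, the order statistics of $m$ uniform points in $[0,1]$ satisfy $U_{(i)}\ge i/(m+1)$ for all $i$ with probability $1/(m+1)$. So there is an event $\mathcal E$, of at least this probability, on which the $i$-th smallest point is $\gg2^iJ$ for every $i$.

Consider a non-empty subset of the points whose signed sum lies in the window. Choose which point is its largest, in $m$ ways, and condition on all the other points. There are at most $2^i$ choices for the rest of the subset whose top element has rank $i$ among these others. For each choice, the largest point must lie in a given interval of length $O(J)$, and on $\mathcal E$ it is $\gg2^iJ$. This has probability $O(2^{-i})$.

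So the expected number of such subsets, counted only on $\mathcal E$, is $O(m^2)$. By Markov's inequality, there are fewer than $\ell^4-1$ of them with probability $\gg1/m$.
\end{proof}

\subsection{Counting products}
Call $X\in\Pi$ \emph{regular} if
\begin{itemize}
\item $|\sigma X|\ge n^{1/d}/y_0$ for every embedding $\sigma$;
\item the part of its numerator composed of small primes has norm at most $W$;
\item it is not divisible by $\fp^2$ for any medium or large $\fp$ with $\Nm\fp\le n^{1/10}$.
\end{itemize}
A coset of an ideal $I$ has at most $C^d(1+\prod_\sigma B_\sigma/\Nm I)$ points with $|\sigma X|\le B_\sigma$ for all $\sigma$. So the first and third conditions fail for $\lesssim n/y_0$ points. If the second fails, then $X$ has a divisor composed of small primes with norm in $(W,Wy_0^d]$. By Rankin's trick, the reciprocal norms of such ideals have sum at most $W^{-1/\log y_0}(\log y_0)^{O(d)}\lesssim1/y_0$. Hence the irregular points have $f$-mass at most $1/\log n$.

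Call $(X,Y)\in\Pi^2$ \emph{good} if both points are regular, both have at most $C\log\ell$ large prime factors, and their sets of medium prime factors form a pair in $\mathcal G$. Apply Lemma \ref{sieve} to $nf$, with $\mathcal P$ the set of all medium primes. By \eqref{pit}, avoiding the medium primes of norm at most $y$ costs only a factor $\ell^{-O(1)}$. So the last condition holds on a set of $(f\times f)$-mass at least $g\ell^{-O(1)}$.

On this set, the lemma and \eqref{pit} show that the mean number of large prime factors of norm at most $n^{1/10}$ is $O(\log\ell)$. There are only $O(1)$ larger factors, counted with multiplicity. Therefore
\begin{equation}\label{goodmass}
\sum_{(X,Y)\ \rm good}f(X)f(Y)\ge g\ell^{-O(1)}.
\end{equation}

The \emph{label} of a good pair consists of the product $XY$, together with the part of the ideal $(X)$ composed of medium and large primes. By regularity, the logarithm of the norm of this part is $\log n+O(\log W)$.

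Each product occurs in at most $\ell^{O(1)}$ labels. Indeed, there are $2^{O(\log\ell)}$ choices for the large primes of $X$. Fix one such choice, and one good pair realising it, with medium primes $(\cS,\cT)$. Any other label with this choice arises by exchanging some $\cS'\subset\cS$ for some $\cT'\subset\cT$, where $|\log\Nm\cS'-\log\Nm\cT'|\ll\log W$. There are at most $\ell^4$ such exchanges.

If good pairs $(X,Y)$ and $(X',Y')$ have the same label, then $\lambda=X'/X$ involves only small primes. Regularity then gives $H_F(\lambda)\le W^2$. By \eqref{northcott}, $\lambda$ lies in a fixed set $\Theta$ with $|\Theta|\le W^5$.

For each $\lambda\in\Theta$, apply Lemma \ref{sieve} to the weights $n^2f(X)f(\lambda X)$ and $n^2f(Y)f(Y/\lambda)$, now with the primes of norm in $(y,z]$. Note that $e(1/\lambda)=e(\lambda)\le1/n$. The $f$-weighted number of quadruples formed by two good pairs with the same label is therefore
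$$\ll\sum_{\lambda\in\Theta}\big(g\,e(\lambda)^2+n^{-2}y^{-1/2}\big)\ll g\,n^{-2}\log W,$$
where the last step is Lemma \ref{energy}.

By \eqref{goodmass} and the Cauchy--Schwarz inequality, there are at least $gn^2\ell^{-O(1)}$ labels. Hence, by Lemma \ref{poisson},
$$|SS|\ge gn^2\ell^{-O(1)}\ge\frac{n^2}{(\log n)^\delta(\log\log n)^{O(1)}}.$$
This completes the proof. \qed

\subsection{Remarks}
It is essential that $S$ is a sum set, and not merely a set with small doubling. There are subsets of $\{1,\dots,n\}$ of density $1-o(1)$ whose product sets have size only $n^2(\log n)^{1-2\log2+o(1)}$; see \cite{XZ}. Lemma \ref{sieve} is where such sets are excluded.

Two questions remain open. We have not determined the power of $\log\log n$ in Theorem \ref{main}, and \eqref{ford} suggests that it should be $3/2$. Also, the argument does not improve the pinned bound for $|(A+a)(A+a')|$ in \cite{RN}, because Proposition \ref{translate} is applied with $Z$ equal to the whole sum set.

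\begin{thebibliography}{99}
\bibitem{Bilu} Yu. Bilu, \emph{Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997).
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem{BV} E. Breuillard and P. Varj\'u, \emph{Entropy of Bernoulli convolutions and uniform exponential growth of linear groups}, J. Anal. Math. 140 (2020).
\bibitem{Dan} H. E. Daniels, \emph{The statistical theory of the strength of bundles of threads I}, Proc. Roy. Soc. London A 183 (1945).
\bibitem{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003).
\bibitem{Ford} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. 168 (2008).
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
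\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).
\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.
\bibitem{MT} F. McSherry and K. Talwar, \emph{Mechanism design via differential privacy}, Proc. FOCS 2007.
\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem}, preprint (2026), github.com/openai/math.
\bibitem{RN} O. Roche-Newton, \emph{A short proof of a near-optimal cardinality estimate for the product of a sum set}, Proc. SoCG 2015.
\bibitem{RNR} O. Roche-Newton and M. Rudnev, \emph{On the Minkowski distances and products of sum sets}, Israel J. Math. 209 (2015).
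\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, \emph{More sum-product type counterexamples: products with shifts and $AA+A$}, arXiv:2606.24583.
\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).
\bibitem{TVbook} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{TV} T. Tao and V. Vu, \emph{John-type theorems for generalized arithmetic progressions and iterated sumsets}, Adv. Math. 219 (2008).
\bibitem{Toth} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica 35 (2015).
\bibitem{XZ} M. W. Xu and Y. Zhou, \emph{On product sets of arithmetic progressions}, Discrete Anal. 2023:10.
\bibitem{Zahl} J. Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\mathbb R^4$}, Discrete Comput. Geom. 54 (2015).
\end{thebibliography}

\end{document}
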